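\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\mathsf Q}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Leb}{\mathrm{Leb}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\frenchspacing

\title[Unique ergodicity of volume and positive entropy]{Uniquely ergodic volume-preserving diffeomorphisms with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ diffeomorphism of $\T^2\times S^5$ which has positive entropy and whose only invariant probability measure is the volume. Thus positive metric entropy does not imply Bohr chaoticity for smooth conservative systems, and the question of Herman and Katok on the compatibility of positive entropy with strict ergodicity has an affirmative answer within the volume-preserving category. The main ingredient is a volume-preserving flow on $S^5$, of entropy $\log 2$, for which the volume is the only non-atomic ergodic measure.
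\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $f$ of a compact metric space $M$ is called \emph{Bohr chaotic} \cite{FFRS} if, for each bounded complex sequence $(w_n)$ with $\limsup_N\frac1N\sum_{n<N}|w_n|>0$, some $\psi\in C(M)$ and some $x\in M$ satisfy
\begin{equation}\label{eq:bohr}
\limsup_{N\to\infty}\frac1N\biggl|\sum_{n=0}^{N-1}w_n\psi(f^nx)\biggr|>0 .
\end{equation}
This property forces positive entropy. The converse is known in several settings:
\begin{itemize}
\item for $C^{1+\delta}$ diffeomorphisms with a non-atomic ergodic hyperbolic measure, by Katok's horseshoe theorem \cite{Katok80,FFRS};
\item for affine maps of tori \cite{FFRS};
\item for principal algebraic $\Z$-actions and, in the corresponding sense, for principal algebraic $\Z^d$-actions defined by atoral polynomials, by work of Fan, Schmidt and Verbitskiy \cite{FSV};
\item for systems with the shadowing property \cite{HLT}.
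\end{itemize}
The algebraic examples may have zero Lyapunov exponents and no horseshoes. Their entropy, however, is carried by Haar measure. This suggests asking whether a diffeomorphism is Bohr chaotic as soon as it preserves a smooth measure of positive entropy.

The basic obstruction to Bohr chaoticity is unique ergodicity \cite{FFRS}. One is therefore led to a question which Herman and Katok raised in the late 1970s (see \cite[p.~141]{Katok80} and \cite{Katok08}): \emph{can a diffeomorphism with positive entropy be uniquely ergodic, or even strictly ergodic, that is, minimal and uniquely ergodic?} Katok \cite{Katok80} excluded this for $C^{1+\delta}$ diffeomorphisms of surfaces, and he recorded in \cite{Katok08} that he had long expected a negative answer in every dimension. Herman \cite{Herman} constructed a minimal analytic diffeomorphism with positive entropy, which is not uniquely ergodic. Sun \cite{Sun} ruled out unique ergodicity for a class of skew products. For homeomorphisms of manifolds, strictly ergodic examples are due to B\'eguin, Crovisier and Le Roux \cite{BCL}, following Rees \cite{Rees}. The closest smooth result in the literature is that of Lin and Tian \cite{LT}. They disprove Katok's intermediate entropy conjecture by $C^\infty$ diffeomorphisms whose entropy is carried by an isolated minimal Cantor set, all other ergodic measures being point masses at fixed points.

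\medskip
In this paper we show that a $C^\infty$ diffeomorphism can have positive entropy while \emph{every} orbit is equidistributed with respect to \emph{volume}. By Ruelle's inequality, Lebesgue-almost every orbit of such a map has a positive Lyapunov exponent.

When the entropy is carried by volume, unwanted orbits cannot be cut out of a horseshoe, since every finite itinerary occurs with positive probability. We use two other ideas. First, we attach to the baker's map infinitely many counters, stored at different scales in one circle coordinate. The $k$-th counter runs fast when the itinerary fails the $k$-th of a sequence of frequency tests, and each of its revolutions costs the orbit a long delay. The mean delay is finite for Lebesgue measure and infinite for all other invariant measures. The counters must move by exact integers in order not to disturb each other, and we make this compatible with smoothness at the price of a null set of fixed points. Second, we remove the fixed points by a category argument. Its key step is that a null set on which a vector field is flat can be moved a long way by a conjugacy which hardly changes the field.

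The category argument is of the type introduced by Anosov--Katok \cite{AK} and Fathi--Herman \cite{FH}, and used by Herman in \cite{Herman}. Smoothing a system by slowing it down near its singularities goes back to Katok \cite{Katok79}. That time changes with fixed points can destroy finite invariant measures is also classical; see Ohno \cite{Ohno}.

\medskip
Section~\ref{s:results} contains the statements and introduces \emph{good} vector fields on $S^5$. In Section~\ref{s:reduction} we derive the main theorem from the existence of a good field. Section~\ref{s:passages} provides the building blocks, and Section~\ref{s:good} assembles them into a good field. Some open questions are collected in Section~\ref{s:remarks}.

\section{Volume-preserving systems}\label{s:results}

Throughout, $\T=\R/\Z$, \emph{smooth} means $C^\infty$, and invariant measures are Borel probability measures. A function or vector field is \emph{flat} at a point if it vanishes there with all its derivatives. The invariant measures and the entropy of a vector field are those of its flow. We write $m$ for the normalized volume of the round sphere $S^5$, and $\vol$ for the product volume on $\T^d\times S^5$.

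\subsection{Tools}
Besides the variational principle and Abramov's formula, we use the following results.
\begin{enumerate}
\item[(F1)] Topological entropy is upper semicontinuous, in the $C^\infty$ topology, on the smooth diffeomorphisms of a closed manifold \cite{Yomdin,Newhouse}.
\item[(F2)] If the difference of two volume forms on a connected manifold has compact support and integral zero, then a compactly supported diffeomorphism carries one form to the other \cite{Moser}.
\item[(F3)] Consider the extension of an ergodic system $(Y,\mu)$ by a measurable cocycle $\varphi\colon Y\to\T^d$. The measure $\mu\times\Leb$ is ergodic unless $e^{2\pi i\langle j,\varphi\rangle}$ is a coboundary for some $j\in\Z^d\smallsetminus\{0\}$. If it is ergodic, it is the only invariant measure projecting to $\mu$ \cite{Furstenberg}. Similarly, for all but countably many rotation speeds, the product of an ergodic map or flow with a circle rotation is ergodic, and the product measure is then the only invariant lift.
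\end{enumerate}

\subsection{Main results}

\begin{thm}\label{thm:main}
For every $d\ge2$ there is a smooth diffeomorphism of $\T^d\times S^5$ which has positive entropy and whose only invariant measure is $\vol$. There is a smooth flow on $\T^3\times S^5$ with the same properties.
\end{thm}

These systems are minimal, because $\vol$ has full support.

\begin{cor}
In every dimension at least $7$ there is a minimal smooth volume-preserving diffeomorphism with positive metric entropy which is not Bohr chaotic and has no invariant measure of smaller entropy.
\end{cor}

\begin{proof}
Let $f$ be given by Theorem~\ref{thm:main}. By (F3), its product with some irrational rotation $\beta$ is uniquely ergodic. Then \eqref{eq:bohr} fails for $w_n=e^{2\pi in\beta}$, for all $\psi$ and all $x$.
\end{proof}

The proof of Theorem~\ref{thm:main} passes through the following notion.

\begin{defn}\label{d:good}
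A smooth vector field $X$ on $S^5$ which preserves $m$, with zero set $Z$, is \emph{good} if:
\begin{enumerate}
\item[(G1)] $m(Z)=0$, and $X$ is flat at every point of $Z$;
\item[(G2)] the ergodic measures of $X$ are $m$ and the point masses at the points of $Z$;
\item[(G3)] the entropy of $X$ with respect to $m$ is $\log2$;
\item[(G4)] $I_*X=-X$ for some $I\in SO(6)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:good}
There exists a good vector field on $S^5$.
\end{thm}

\section{Unique ergodicity from a good vector field}\label{s:reduction}

In this section we assume Theorem~\ref{thm:good} and prove Theorem~\ref{thm:main}. Fix a good field $X$, with flow $\phi^t$. On $M=\T\times\T^2\times S^5$, with coordinates $(\theta,b,x)$ and $b=(b_1,b_2)$, consider the fields
\[
W_{\tau,a}=\tau\partial_\theta+a(b)X,\qquad \tau>0,\quad a\in C^\infty(\T^2).
\]
They preserve $\vol$ and each \emph{level} $\T\times\{b\}\times S^5$. We call $a$ \emph{admissible} if
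\[
\int_{\T^2}a>1\qquad\text{and}\qquad\min a<0 .
\]
Let $\mathcal C$ be the set of all fields $H_*W_{\tau,a}$, where $a$ is admissible and $H$ is a volume-preserving diffeomorphism of $M$.

\begin{thm}\label{thm:generic}
A residual set of fields in the $C^\infty$ closure $\overline{\mathcal C}$ have $\vol$ as their only invariant measure, and have entropy at least $\log 2$.
\end{thm}

For $f\in C(\T^2)$ and $\psi\in C(M)$ we write
\[
\bar f(c)=\int_\T f(b_1,c)\,db_1,\qquad [\psi](b)=\iint\psi(\theta,b,x)\,d\theta\,dm(x).
\]
We regard $\bar f$ also as a function of $b$ which depends only on $b_2$.

\subsection{Three lemmas}

\begin{lem}\label{lem:drift}
For $n\ge1$ there are volume-preserving diffeomorphisms $H_n$ of $M$ with
\[
W_{\tau,a}+\tfrac\tau n\partial_{b_1}=(H_n)_*W_{\tau/n,\bar a},
\]
such that $[\psi\circ H_n]\to\overline{[\psi]}$ uniformly for every $\psi\in C(M)$.
\end{lem}

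\begin{proof}
Choose $\beta\in C^\infty(\T^2)$ with $\frac\tau n\partial_{b_1}\beta=a-\bar a$. Let $H_n$ be the map $(\theta,b_1,b_2,x)\mapsto(n\theta+b_1,\theta,b_2,x)$ followed by $(\theta,b,x)\mapsto(\theta,b,\phi^{\beta(b)}x)$. The first map carries $W_{\tau/n,\bar a}$ to $\tau\partial_\theta+\frac\tau n\partial_{b_1}+\bar aX$, and the second adds $(a-\bar a)X$. The last assertion holds because $\phi^t$ preserves $m$ and the closed curves $\theta\mapsto(n\theta+b_1,\theta)$ equidistribute in $\T^2$, uniformly in $b_1$.
\end{proof}

\begin{lem}\label{lem:circles}
Let $a$ be admissible, $a(p)<0$, $f\in C(\T^2)$ and $\eps>0$. There is an area-preserving diffeomorphism $g$ of $\T^2$ such that $a'=\overline{a\circ g}$ and $f'=\overline{f\circ g}$ have the following properties.
\begin{enumerate}
\item $|f'|<\max\{|\int f|,|f(p)|\}+\eps$ everywhere.
\item $a'$ is admissible, and is positive outside an arc $\Gamma\subset\T$ of length less than $\eps$.
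\item $a'$ vanishes on two subintervals of $\Gamma$, and between them, in $\Gamma$, there is a point $c_0$ with $a'(c_0)>0$ and $|f'(c_0)-\int f|<\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Closed geodesics in long rational directions equidistribute. After an area-preserving affine change of coordinates we may therefore assume that $\bar a>0$, that $|\bar f-\int f|<\eps/2$, and that $p$ lies on the circle $b_2=0$. Choose a smooth probability density $w(b_1)$ so concentrated near $p$ that $\int a(b_1,0)w\,db_1<0$ and $|\int f(b_1,0)w\,db_1-f(p)|<\eps/2$. Put $v=w-1$.

Let $\Lambda\in C^\infty(\T)$ satisfy $1+\Lambda'(c)v(b_1)>0$. Then
\[
\gamma(b_1,c)=(b_1,\,c+\Lambda(c)v(b_1))
\]
is a diffeomorphism of $\T^2$. Its Jacobian $1+\Lambda'v=(1-\Lambda')+\Lambda'w$ has mean $1$ on each horizontal circle. Reparametrizing these circles, we obtain an area-preserving $g$ with
\begin{equation}\label{eq:average}
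\overline{f\circ g}(c)=\int_\T f(\gamma(b_1,c))\bigl(1-\Lambda'(c)+\Lambda'(c)w(b_1)\bigr)\,db_1 .
\end{equation}
The same formula for $a$ reads $a'=(1-\Lambda')A_0(c,\Lambda)+\Lambda'A_1(c,\Lambda)$, where
\[
A_0(c,l)=\int a(b_1,c+lv)\,db_1,\qquad A_1(c,l)=\int a(b_1,c+lv)\,w\,db_1 .
\]
Near $(0,0)$ we have $A_0>0>A_1$. Hence there is $\nu>0$ such that $\lambda=A_0/(A_0-A_1)$ satisfies $0<\lambda<1/(1+\nu)$ near $(0,0)$.

Choose a smooth $\mu\colon[0,1]\to[0,1+\nu]$ which vanishes near $0$ and $1$, exceeds $1$ somewhere, equals $1$ on two intervals, and has a zero between these intervals. For small $\delta$ define $\Lambda$ on $\Gamma=[0,\delta]$ by
\[
\Lambda'(c)=\mu(c/\delta)\,\lambda(c,\Lambda(c)),\qquad\Lambda(0)=0 .
\]
Then $0\le\Lambda'<1$ and $a'=(1-\mu(c/\delta))A_0$ on $\Gamma$. Extend $\Lambda$ smoothly to $\T$ with $\Lambda'=O(\delta)$ outside $\Gamma$. Then $\Lambda=O(\delta)$ everywhere, and $\int a'=\int a$. For small $\delta$ all assertions follow from \eqref{eq:average}, with $c_0/\delta$ the chosen zero of $\mu$.
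\end{proof}

\begin{lem}\label{lem:null}
Let $\Omega$ be a connected manifold with a volume form, and let $O\subset\Omega$ be an open ball. Let $C$ be a compact null set which lies in an open subset of $\Omega$ diffeomorphic to Euclidean space, and suppose that $\Omega\smallsetminus C$ is connected. Then some compactly supported volume-preserving diffeomorphism maps $C$ into $O$.
\end{lem}

\begin{proof}
Let $\omega$ be the volume form, and take a compactly supported diffeomorphism $h$ with $h(C)\subset O$. Since $h(C)$ is null, there is a volume form $\omega'$ which equals $h_*\omega$ near $h(C)$, equals $\omega$ outside a compact subset of $O$, and satisfies $\int_O\omega'=\int_O\omega$. By (F2) there are diffeomorphisms $h_1$ and $h_2$, compactly supported in $\Omega\smallsetminus h(C)$ and in $O$ respectively, with $(h_1)_*h_*\omega=\omega'$ and $(h_2)_*\omega'=\omega$. Take $h_2h_1h$.
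\end{proof}

\subsection{Equidistribution of all orbits}

Fix $0<\eps<1$. For $\psi\in C(M)$ with $\int\psi\,d\vol=0$ and $|\psi|\le1$, let $\mathcal U(\psi,\eps)$ be the set of fields all of whose invariant measures $\nu$ satisfy $|\int\psi\,d\nu|<6\eps$. This set is open, because limits of invariant measures of converging fields are invariant.

\begin{prop}\label{prop:dense}
$\mathcal C\cap\mathcal U(\psi,\eps)$ is dense in $\mathcal C$.
\end{prop}

\begin{proof}
It suffices to show, for all admissible $a$ and all $\psi$ as above, that $W=W_{\tau,a}$ lies in the closure of $\mathcal C\cap\mathcal U(\psi,\eps)$. We use the following reduction repeatedly. If $(H_n)_*W_n\to W$, with $H_n$ volume-preserving and $W_n=W_{\tau_n,a_n}$ for admissible $a_n$, then it is enough to treat the pairs $(W_n,\psi\circ H_n)$ with $n$ large. In particular, we may conjugate by the map $g$ of Lemma~\ref{lem:circles} and then apply Lemma~\ref{lem:drift}. This replaces $a$ by $a'$, and $[\psi]$ by a function arbitrarily close to $\overline{[\psi]\circ g}$.

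\medskip\noindent\textbf{\textit{Step 1. A well distributed level of negative speed.}}
Apply this reduction with $f=[\psi]$ and a very small value of $\eps$ in Lemma~\ref{lem:circles}. Now $a=a(b_2)$ vanishes on two intervals. The short arc between them contains a point $c_0$ with $a(c_0)>0$ and $|[\psi](b_1,c_0)|<\eps$ for all $b_1$.

Choose a smooth loop $c\mapsto I_c\in SO(6)$ which equals $I$ on this arc and the identity on the opposite arc, and which varies only inside the two intervals. Conjugation by $(\theta,b,x)\mapsto(\theta,b,I_{b_2}x)$ changes the sign of $a$ on the short arc and does not change $[\psi]$. As the arc is short and $\max|a|$ has not increased, the new function $a$ is admissible. So we may assume that
\[
a(p)<0\quad\text{and}\quad|[\psi](p)|<\eps\quad\text{for some }p\in\T^2 .
\]

\medskip\noindent\textbf{\textit{Step 2. All levels are well distributed on average.}}
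Apply the reduction again, with $f=[\psi]$ and this point $p$. We may then assume that $|[\psi]|<2\eps$ everywhere and that $\{a=0\}$ has area less than $\eps$. After a translation, we may also assume that $a$ vanishes on a band $\Delta=\T\times(0,1/n)$, where $n>2/\eps$.

By (F3) and Fubini's theorem, an arbitrarily small change of $\tau$ makes $\Leb\times m$ ergodic on almost every level with $a(b)\ne0$. By (G2) and (F3), the ergodic measures on such a level are
\begin{equation}\label{eq:level}
\Leb\times\delta_b\times m\qquad\text{and}\qquad\Leb\times\delta_b\times\delta_z\quad(z\in Z).
\end{equation}

\medskip\noindent\textbf{\textit{Step 3. Moving the fixed points.}}
For $b\in\Delta$, the function $x\mapsto\int\psi(\theta,b,x)\,d\theta$ has mean $[\psi](b)$. Since $S^5$ is connected, the open set
\[
O=\Bigl\{(b,x)\in\Delta\times S^5:\ \Bigl|\int\psi(\theta,b,x)\,d\theta\Bigr|<2\eps\Bigr\}
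\]
is nonempty. As $Z$ is closed and null, we can choose a closed round ball $D\subset S^5\smallsetminus Z$ and small open balls $O_1,\dots,O_{n-1}$ with disjoint closures in $O\cap(\Delta\times D)$.

Choose a closed rectangle $K_0\subset\Delta$ and put $K_i=K_0+(0,i/n)$. We take $K_0$ so large that $K=K_1\cup\dots\cup K_{n-1}$ has area greater than $1-\eps$ and contains an open set on which $a<0$. The null set $K_0\times Z$ lies in the product of an open rectangle and $S^5\smallsetminus D$. Its complement in $\Delta\times S^5$ is connected, and remains so after the closed balls $\overline{O_j}$ are removed. By Lemma~\ref{lem:null} there are volume-preserving diffeomorphisms $G_i$ of $\T^2\times S^5$, compactly supported in $\Delta\times S^5$, such that $G_i(K_0\times Z)\subset O_i$ and $G_i$ is the identity on $O_j$ for $j\ne i$.

Let $Z_\delta$ be the $\delta$-neighbourhood of $Z$, with $\delta$ so small that $Z_\delta\cap D=\varnothing$. Take a smooth function $\zeta_\delta$, supported in $Z_\delta$ and equal to $1$ on $Z$, with $\|\zeta_\delta\|_{C^r}=O(\delta^{-r})$ for each $r$. Put
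\[
\Phi_\delta(b_1,b_2,x)=\bigl(b_1,\,b_2-\zeta_\delta(x)/n,\,x\bigr),\qquad
H_\delta=G_{n-1}\Phi_\delta\cdots G_2\Phi_\delta\,G_1\Phi_\delta .
\]
The map $H_\delta$ preserves volume and is the identity on $K\times(S^5\smallsetminus Z_\delta)$. The first $i$ factors $\Phi_\delta$ carry $K_i\times Z$ to $K_0\times Z$. Then $G_i$ sends this set into $O_i$, where it stays. Therefore
\begin{equation}\label{eq:moved}
H_\delta(K\times Z)\subset O .
\end{equation}

The map $H_\delta$ is supported in $S_\delta=(\Delta\times S^5)\cup(\T^2\times Z_\delta)$, and each $C^r$ norm of $H_\delta^{\pm1}$ is bounded by a power of $1/\delta$. By (G1), on $S_\delta$ every derivative of the field $aX$ is $O(\delta^k)$ for all $k$. Letting $H_\delta$ act trivially on $\theta$, we conclude that $(H_\delta)_*W\to W$ in $C^\infty$ as $\delta\to0$. We may thus replace $\psi$ by $\psi\circ H_\delta$ with $\delta$ small. By \eqref{eq:moved}, and because $m(Z_\delta)\to0$, all the measures \eqref{eq:level} with $b\in K$ now give $\psi$ an integral of modulus less than $3\eps$.

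\medskip\noindent\textbf{\textit{Step 4. Averaging over the levels.}}
Let $e(b)$ be the maximum of $|\int\psi\,d\nu|$ over the $W$-invariant measures $\nu$ on the level $b$. This function is upper semicontinuous and at most $1$. By Steps 2 and 3, $e<3\eps$ almost everywhere on $K\cap\{a\ne0\}$. Hence $\int e<5\eps$, and $e(p)<3\eps$ at some point $p$ with $a(p)<0$. Choose a continuous $f\ge e$ which satisfies the same two inequalities. After conjugating by the map given by Lemma~\ref{lem:circles}, we may assume that $\bar f<6\eps$ and that $\bar a$ is admissible.

The fields $W+\frac\tau j\partial_{b_1}$ belong to $\mathcal C$, by Lemma~\ref{lem:drift}, and converge to $W$ as $j\to\infty$. Let $\nu$ be a limit of invariant measures of these fields. Then $\nu$ is $W$-invariant, and its projection $\nu'$ to $\T^2$ is invariant under translations in $b_1$. Disintegrating $\nu$ over the levels gives
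\[
\Bigl|\int\psi\,d\nu\Bigr|\le\int f\,d\nu'\le\max\bar f<6\eps .
\]
By compactness, $W+\frac\tau j\partial_{b_1}\in\mathcal U(\psi,\eps)$ for all large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\psi$ run through a countable dense set of the functions considered above, and let $\eps=1/2,1/3,\dots$. By Proposition~\ref{prop:dense} and Baire's theorem, the sets $\mathcal U(\psi,\eps)$ have a residual intersection in $\overline{\mathcal C}$. The fields in this intersection have $\vol$ as their only invariant measure.

An admissible $a$ exceeds $1$ somewhere. By (G3), every field in $\mathcal C$ has topological entropy at least $\log2$. By (F1), applied to time-one maps, so does every field in $\overline{\mathcal C}$. The variational principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:generic} gives the flow. We may choose it so close to some $W_{\tau,a}$ that $\theta$ increases along its orbits. The return map to $\{\theta=0\}=\T^2\times S^5$ is then a smooth uniquely ergodic diffeomorphism. It has positive entropy by Abramov's formula. Its invariant measure is the normalized flux, which has a smooth positive density. By (F2), a conjugate of the return map preserves $\vol$. For $d>2$, take products with circle rotations and use (F3).
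\end{proof}

\section{Passages and plugs}\label{s:passages}

We now prepare the proof of Theorem~\ref{thm:good}. Let $\cube=[0,1]^3$, let $\mathcal N$ be the standard Gaussian distribution function, and put
\[
p(x)=\tan\pi\bigl(x-\tfrac12\bigr),\qquad\kappa=\mathcal N\circ p,\qquad J(x)=\kappa'(x_1)\kappa'(x_2)\kappa'(x_3)\quad(x\in\cube).
\]
Then $\kappa$ is a smooth increasing homeomorphism of $[0,1]$ with $\kappa(1-x)=1-\kappa(x)$. Its derivative is positive in $(0,1)$ and flat at the end points. The product of $J$ with any polynomial in $p(x_1),p(x_2),p(x_3)$ is smooth on $\cube$ and flat on $\partial\cube$.

We work on $\R\times\cube\times\T$, with coordinates $(t,x,u)$ and volume $dt\,dx\,du$, and start from the field $X^\circ=J(x)\partial_t$. Its orbits are described by their \emph{labels} $(\ell,u)$, where
\[
\ell=(\xi,y,z)=\ell(x)=(\kappa(x_1),\kappa(x_2),\kappa(x_3)).
\]
The flux of $X^\circ$ is Lebesgue measure in the labels.

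\begin{defn}
A \emph{passage} over $[t_0,t_1]$ is a smooth divergence-free field $X$ on $[t_0,t_1]\times\cube\times\T$ with the following properties. It equals $X^\circ$ for $t$ near $t_0$ and $t_1$, and $dt(X)\ge0$. The set $\{dt(X)=0\}$ is null and contains all points with $x\in\partial\cube$, and $X$ is flat at each point of this set.

The passage \emph{realizes} a partially defined map $G$ of the labels if every orbit which crosses from $t_0$ to $t_1$ enters with a label in the domain of $G$ and leaves with the image of this label.
\end{defn}

Passages over adjacent intervals can be concatenated. Most of ours come from smooth maps $\Psi(t,x,u)$ into the label space, through the formula
\[
\iota_{X_\Psi}(dt\wedge dx_1\wedge dx_2\wedge dx_3\wedge du)=\Psi^*(d\xi\wedge dy\wedge dz\wedge du).
\]
The field $X_\Psi$ is divergence-free, $\Psi$ is constant along its orbits, and $dt(X_\Psi)$ is the Jacobian of $\Psi(t,\cdot)$. Moreover, $X_\Psi$ is flat wherever the differential of one component of $\Psi$ is flat. For $\Psi=(\ell(x),u)$ we recover $X^\circ$.

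By a \emph{cutoff} we mean a smooth function $\lambda$ with values in $[0,1]$ such that $1-\lambda$ is flat wherever it vanishes.

\subsection{Turns}
Each $A\in SO(3)$ acts on the open cube, preserving Lebesgue measure, if we identify the cube with $\R^3$ by applying $\mathcal N^{-1}$ to each coordinate. Cut the cube into finitely many slabs $I_j\times(0,1)^2$, and identify each of them affinely with the unit cube. A \emph{turn} is a map which acts on each open slab by some $A_j\in SO(3)$ and does not change $u$.

\begin{lem}\label{lem:turn}
Every turn is realized by a passage over any given interval.
\end{lem}

\begin{proof}
Let $\hat\kappa$ be the map of $[0,1]$ which is an affinely rescaled copy of $\kappa$ on each $I_j$. On the first third of the time interval use $X_\Psi$, where the first component of $(\ell(x),u)$ is replaced by $(1-\lambda(t))\kappa(x_1)+\lambda(t)\hat\kappa(x_1)$, and the cutoff $\lambda$ rises from $0$ to $1$. On the last third let $\lambda$ return to $0$. Where $\lambda=1$, the field is flat on the boundaries of the slabs and equals $J(x')\partial_t$ on each slab, $x'$ being the normalized coordinates of the slab.

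On the middle third use
\[
J(x')\bigl(\partial_t+\lambda_1'(t)\,\Omega_j\bigr),
\]
where $\lambda_1$ rises from $0$ to $1$, and $\Omega_j$ is a linear vector field in the coordinates $p(x'_i)$ generating $A_j$. This field is smooth and flat on the boundary of the slab. It is divergence-free because $\Omega_j$ preserves the Gaussian measure $J(x')\,dx'$. Orbits whose labels lie on the boundary of a slab do not cross, and the others undergo the turn.
\end{proof}

\subsection{Shears}
For $g\in C^\infty[0,1]$, the shear $(\ell,u)\mapsto(\ell,u+g(\xi))$ is realized by the passage $J(x)(\partial_t+\lambda'(t)g(\xi)\partial_u)$, where $\lambda$ rises from $0$ to $1$. Near the face $\xi=0$ we can also realize discontinuous shears, at small cost.

\begin{lem}\label{lem:shear}
Fix a time interval, an integer $k\ge1$, and a function $q(y)$ which is constant on the dyadic intervals of some length $2^{-n}$. There is a smooth function $e$ on $[0,1]$, equal to $1$ near $0$ and to $0$ on $[2^{-k},1]$, with the following property. For all sufficiently small $c>0$, the map
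\[
(\ell,u)\mapsto(\ell,\,u+c\,e(\xi)q(y))
\]
is realized by a passage $X$ which equals $X^\circ$ where $\xi\ge2^{-k}$ and satisfies $\|X-X^\circ\|_{C^k}<2^{-k}$.
\end{lem}

\begin{proof}
Let $h$ be the map of $[0,1]$ which is a rescaled copy of $\kappa$ on each of the dyadic intervals. Let $\lambda_0$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\lambda_1(t)$ be a cutoff which vanishes near the ends of the time interval and equals $1$ on its middle third. Put
\[
Y=\kappa(x_2)+\lambda_1(t)\lambda_0(x_1/\delta)\bigl(h(\kappa(x_2))-\kappa(x_2)\bigr),\qquad\Psi=(\kappa(x_1),Y,\kappa(x_3),u).
\]
Then $X_\Psi$ is a passage realizing the identity. The difference $X_\Psi-X^\circ$ is supported in $\{x_1\le2\delta\}$ and contains the factor $\kappa'(x_1)$. Its $C^k$ norm is therefore $O(\delta^{-k-1}\|\kappa'\|_{C^k[0,2\delta]})$, which tends to $0$ with $\delta$. Fix $\delta$ so that this norm is less than $2^{-k-1}$ and $\kappa(2\delta)<2^{-k}$.

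Choose $e$ with support in $[0,\kappa(\delta))$, and let $\lambda_2$ rise from $0$ to $1$ inside the middle third. Put
\[
X=X_\Psi+c\,\lambda_2'(t)\,e(\kappa(x_1))\,q(Y)\,dt(X_\Psi)\,\partial_u .
\]
On the support of the added term we have $Y=h(\kappa(x_2))$, and $dt(X_\Psi)$ contains the factor $h'(\kappa(x_2))$, which is flat at the jumps of $q(Y)$. So the added term is smooth. It is divergence-free because it does not depend on $u$. Along crossing orbits $du/dt=c\lambda_2'(t)e(\xi)q(y)$, as required.
\end{proof}

\subsection{Plugs}\label{ss:plugs}
Consider the block $\mathbb B=[0,1]\times\cube\times[-1,1]$, with coordinates $(s,x,w)$ in place of $(t,x,u)$. Its \emph{core} is the set $\{\frac13\le s\le\frac23,\ |w|\le\frac12\}$. A \emph{plug} is a field $X_\Psi$ on $\mathbb B$ such that $\Psi=(\ell(x),w)$ near $s=0,1$ and near $w=\pm1$, the field is flat for $x\in\partial\cube$, and $ds(X_\Psi)>0$ elsewhere. All orbits with $x\notin\partial\cube$ cross a plug and leave it with their original labels.

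\begin{lem}\label{lem:plugs}
There is an absolute constant $c_0>0$ for which the following hold.
\begin{enumerate}
\item \textup{(Delay.)} For each positive step function $\omega$ on $[0,1]$ there is a plug in which every orbit with label $(\xi,y,z,w)$, $|w|\le\frac12$, spends time at least $c_0\,\omega(\xi)/\int\omega$.
\item \textup{(Narrowing.)} For each smooth $c\colon\cube\to[-\frac12,\frac12]$ there is a family of plugs, indexed by $\eta\in(0,\frac14]$ and bounded in every $C^k$ norm, such that $\Psi=(\ell(x),\,c(\ell(x))+2\eta w)$ on the core. There the field equals $2\eta J(x)\partial_s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The probability density $(\kappa^{-1})'$ tends to infinity at $0$ and $1$. So there is a smooth positive probability density on $(0,1)$ which agrees with it near the ends and is at least $\omega/(2\int\omega)$. Write this density as $(\kappa_1^{-1})'$, so that $\kappa_1=\kappa$ near the ends. Replace the first component of $(\ell(x),w)$ by $(1-\lambda)\kappa(x_1)+\lambda\kappa_1(x_1)$, where $\lambda(s,w)$ is a compactly supported cutoff equal to $1$ on the core. On the core the field is $\kappa_1'(x_1)\kappa'(x_2)\kappa'(x_3)\partial_s$. Thus $c_0=1/(6\max\kappa'^2)$ works.

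(2) For $\eta=0$ and $\eta=\frac14$, choose maps $\gamma_\eta(c,\cdot)$ of $[-1,1]$, smooth in $(c,w)$, which are the identity near $\pm1$ and equal $c+2\eta w$ for $|w|\le\frac12$. We require $\partial_w\gamma_0\ge0$ and $\partial_w\gamma_{1/4}>0$. Interpolate linearly in $\eta$. Take for the last component of $\Psi$ the function $(1-\lambda(s))w+\lambda(s)\gamma_\eta(c(\ell(x)),w)$, where $\lambda$ is a compactly supported cutoff equal to $1$ on $[\frac13,\frac23]$. The field depends affinely on $\eta$. The formula on the core holds because the differential of $c(\ell(x))$ does not contribute to the wedge product.
\end{proof}

We shall nest plugs inside each other. Suppose that a passage realizes the identity. A \emph{chamber} in it is a box $C=I\times\cube\times I'$, identified affinely with $\mathbb B$, together with a smooth \emph{centre} $c_C\colon\cube\to\R$ and a \emph{width} $\eta_C>0$, such that:
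\begin{itemize}
\item on $C$ the field equals $(2\eta_C/\vol\, C)\,J(x)\partial_s$;
\item for $|w|\le1$ and $x\notin\partial\cube$, the orbit which enters the passage with label $\bigl(\ell(x),\,c_C(\ell(x))+\eta_Cw\bigr)$ runs through $C$ along $[0,1]\times\{(x,w)\}$.
\end{itemize}
For example, $I\times\cube\times[-\frac14,\frac14]$ is a chamber for $X^\circ$, with centre $0$ and width $\frac14$. If $I$ is cut into pieces, each piece is a chamber with the same centre and width.

To \emph{insert} a plug in a chamber is to substitute it for $J(x)\partial_s$. The passage still realizes the identity. If we insert the narrowing plug with data $c$ and $\eta$, its core becomes a chamber with centre $c_C+\eta_Cc$ and width $\eta\,\eta_C$. The position of this new box does not depend on $\eta$.

\section{Construction of a good vector field}\label{s:good}

\subsection{The base map}
Fix an irrational $\alpha\in(0,1)$. Let $T$ be the product of the baker's map and the rotation by $\alpha$:
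\[
T(\xi,y,z)=\Bigl(2\xi-\lfloor2\xi\rfloor,\ \tfrac12\bigl(y+\lfloor2\xi\rfloor\bigr),\ z+\alpha\bmod1\Bigr).
\]
We regard $T$ as defined on the four open boxes cut out by the planes $\xi=\frac12$ and $z=1-\alpha$. Labels are called \emph{regular} if all their forward and backward iterates are defined. Identities between functions below refer to regular labels. In terms of the binary digits $\xi=.a_0a_1\ldots$ and $y=.a_{-1}a_{-2}\ldots$, the map $T$ is the shift. Put
\[
\sigma(\xi,y,z)=(\xi,1-y,1-z),\qquad\rho(\xi,y,z)=(y,\xi,1-z),\qquad\rho'=\rho T .
\]
Both $\sigma$ and $\rho$ are given by rotations through $\pi$. On each of the four boxes, $\rho'$ is the map $\rho$ in the normalized coordinates of that box. So $\rho'$ is an involution and $\rho'T\rho'=T^{-1}$. On digits it acts by $a_j\mapsto a_{-j}$.

There are turns $A_0,A_1,A_2$ such that
\begin{equation}\label{eq:turns}
A_0\sigma A_0^{-1}=\rho,\qquad(A_2A_1)\rho'(A_2A_1)^{-1}=\sigma .
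\end{equation}
Indeed, all rotations through $\pi$ are conjugate in $SO(3)$, which gives $A_0$. Let $A_1$ permute the normalized coordinates cyclically in each of the two slabs $\xi\lessgtr\frac12$, so that the four boxes become four slabs. On each of these, $A_1\rho'A_1^{-1}$ is a rotation through $\pi$, and $A_2$ is chosen to conjugate it to $\sigma$. Since $\sigma$ does not change the first coordinate, the result is $\sigma$ on the whole cube.

A function of $(\xi,y)$ is called \emph{piecewise smooth} if, on each open dyadic square of some fixed size, it agrees with a smooth function on $[0,1]^2$. These finitely many smooth functions are its \emph{branches}. The class is stable under composition with $T^{\pm1}$ and $\rho'$. If $f$ is piecewise smooth, then $f\circ T^j-f=\vartheta\circ T-\vartheta$ with $\vartheta$ piecewise smooth, for every $j\in\Z$.

\subsection{Counters and chambers}\label{ss:induction}
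Divide $[0,\frac12]$ into five consecutive intervals. They will carry, in this order, the turn $A_0$, a \emph{delay passage} realizing the identity, a shear, the turn $A_1$ and the turn $A_2$. Inside the shear interval reserve disjoint subintervals $I_0,I_1,\dots$, which accumulate at an interior point.

We shall construct integers $Q_k$ and $P_k$, positive integer-valued step functions $\chi_k(\xi)$, piecewise smooth functions $\vartheta_k$, finite sets $V_k\subset Q_k^{-1}\Z/\Z$, and nested generations of chambers in the delay passage. The chambers of generation $k$ will have a common width $\eta_k$. Write
\[
\Phi_k=\sum_{j=1}^k\frac{\chi_j}{Q_j},\qquad\Theta_k=\sum_{j=1}^k\frac{\vartheta_j}{Q_j},\qquad S_k(\ell,v)=(T\ell,\,v+\Phi_k(\ell)).
\]
Two properties will be maintained.
\begin{enumerate}
\item[(H$_k$)] If $v\in Q_k^{-1}\Z/\Z$, then among any $P_k$ consecutive points of the $S_k$-orbit of $(\ell,v)$ there is one whose second coordinate lies in $V_k$.
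\item[(C$_k$)] For each regular $\ell$ and each $v\in V_k$, some chamber $C$ of generation $k+1$ has $c_C(\ell)=v+\Theta_k(\ell)\bmod1$.
\end{enumerate}

Start with $Q_0=P_0=1$ and $V_0=\{0\}$. Generation $0$ is one chamber of $X^\circ$, with centre $0$ and width $\eta_0=\frac14$. It receives the narrowing plug with $c=0$, whose core is generation $1$. At the beginning of step $k\ge1$, the positions and centres of the chambers of generation $k$ are known, but $\eta_k$ is not. We make the following choices in order.

\medskip\noindent\textbf{\textit{Step 1. The test.}}
Let $\upsilon_k$ be the least volume of a chamber of generation $k$, and choose an integer
\begin{equation}\label{eq:L}
L_k\ge kP_{k-1}/\upsilon_k .
\end{equation}
Let $E_k$ be the set of labels for which some word $\mathbf a$ of length $|\mathbf a|\le k$ occurs in $a_0\dots a_{n_k-1}$ with a frequency differing from $2^{-|\mathbf a|}$ by more than $1/k$. By the law of large numbers we can take $n_k\ge k$ so large that $L_k\Leb(E_k)\le1$. Put
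\[
\chi_k=\epsilon_k+L_k1_{E_k},\qquad\omega_k=\sum_{j=0}^{P_{k-1}-1}(2+L_k1_{E_k})\circ T^j .
\]
Then $\omega_k$ is a step function of $\xi$ with $\int\omega_k\le3P_{k-1}$. The number $\epsilon_k\in\{1,2\}$ will be fixed at the very end. All other choices are made so as to work for every sequence $(\epsilon_j)$.

\medskip\noindent\textbf{\textit{Step 2. Moving the jumps to the boundary.}}
Write $n=n_k$. The map $T^n$ sends the column $j2^{-n}<\xi<(j+1)2^{-n}$ onto a dyadic row of height $2^{-n}$, with $\xi\mapsto2^n\xi-j$. On that row let $q_k(y)$ be the jump of $\chi_k$ at $j2^{-n}$, taken to be $0$ for $j=0$. Let $e_k$ be given by Lemma~\ref{lem:shear} for $q_k$, $k$ and the interval $I_k$. Put
\[
f_k=e_k(\xi)q_k(y),\qquad g_k=\chi_k-f_k\circ T^n .
\]
The jumps cancel, so $g_k$ is a smooth function of $\xi\in[0,1]$.

The definition of $E_k$ is invariant under reversal of words, whence $\chi_k\circ\rho'=\chi_k\circ T^{-(n-1)}$. Also $f_k\circ T^n\circ\rho'=(f_k\circ\rho')\circ T^{-n}$. Consequently
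\begin{equation}\label{eq:cohom}
\tfrac12\bigl((g_k+f_k)+(g_k+f_k)\circ\rho'\bigr)=\chi_k+\vartheta_k\circ T-\vartheta_k
\end{equation}
for a piecewise smooth function $\vartheta_k$, which we can take to be independent of $\epsilon_k$.

\medskip\noindent\textbf{\textit{Step 3. The plugs.}}
Choose an integer $R_k\ge2(P_{k-1}+1)(L_k+3)$ such that all branches of $\vartheta_k$ have modulus at most $R_k-1$. Cut each chamber of generation $k$ into two halves in the direction of $t$. The first half receives the delay plug for $\omega_k$. The second half is cut into equal pieces, one for each integer $0\le i<R_k$ and each branch $\vartheta$ of $\vartheta_k$. This piece receives the narrowing plug with
\[
c=\frac{i+\vartheta}{4R_k},\qquad\eta=\frac{\eta_{k+1}}{\eta_k}.
\]
The cores of these narrowing plugs form generation $k+1$. Their total volume is less than half that of generation $k$.

\medskip\noindent\textbf{\textit{Step 4. The scale.}}
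Finally, choose a large multiple $Q_k$ of $Q_{k-1}$, and set
\[
\eta_k=\frac{4R_k}{Q_k},\qquad G_k=V_{k-1}+\Bigl[0,\frac{R_k}{Q_k}\Bigr),\qquad V_k=G_k\cap Q_k^{-1}\Z/\Z,\qquad P_k=2Q_k+P_{k-1}.
\]
We take $Q_k$ so large that:
\begin{enumerate}
\item[(a)] $R_k/Q_k\le2^{-k}/Q_{k-1}$ and $\eta_k\le\eta_{k-1}/4$;
\item[(b)] $\|g_k\|_{C^k}/Q_k\le2^{-k}$, and $c=1/(2Q_k)$ is small enough for Lemma~\ref{lem:shear};
\item[(c)] on the chambers of generation $k$, the field has $C^k$ norm at most $2^{-k}$ both before and after the plugs of Step 3 are inserted, whatever the value of $\eta_{k+1}\le\eta_k/4$.
\end{enumerate}
Condition (c) can be met. The field in question is $\eta_k$ times a field in a bounded family, and this family was fixed before $Q_k$.

\medskip
The new centres are the functions $c_C+(i+\vartheta)/Q_k$, so (C$_k$) follows from (C$_{k-1}$). Property (H$_k$) is part of the next lemma.

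By (a), the sums $\Phi=\lim\Phi_k$ and $\Theta=\lim\Theta_k$ converge uniformly, and
\begin{equation}\label{eq:tails}
0\le\Phi-\Phi_k\le1/Q_k,\qquad|\Theta-\Theta_k|\le1/Q_k .
\end{equation}
Put $S(\ell,v)=(T\ell,v+\Phi(\ell))$.

\begin{lem}\label{lem:counter}
Property \textup{(H$_k$)} holds for all $k$. Every ergodic $S$-invariant measure $\bar\nu$ on the regular labels satisfies
\begin{equation}\label{eq:visits}
\int1_{G_k}(v)\,\omega_k(\ell)\,d\bar\nu\ \ge\ \frac{R_k}{4Q_k}\int\chi_k\,d\bar\nu\qquad(k\ge1).
\end{equation}
\end{lem}

\begin{proof}
Assume (H$_{k-1}$), and abbreviate $P=P_{k-1}$ and $L=L_k+3$. Let $(\ell_j,v_j)$ be an orbit of $S_k$ or of $S$. Write $v_j=v_j'+v_j''$, with $v_j'\in Q_{k-1}^{-1}\Z/\Z$ and $0\le v_j''<1/Q_{k-1}$.

By \eqref{eq:tails}, $v''$ moves forward on a circle of length $1/Q_{k-1}$. Its $j$-th step lies between $\chi_k(\ell_j)/Q_k$ and $(\chi_k(\ell_j)+1)/Q_k$, and hence between $1/Q_k$ and $L/Q_k$. Except at the steps where $v''$ completes a revolution, $(\ell,v')$ evolves by $S_{k-1}$.

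Call $j$ \emph{marked} if $PL\le Q_kv_j''<R_k$. Then no revolution was completed during the preceding $P$ steps. By (H$_{k-1}$), one of $v_{j-P+1},\dots,v_j$ lies in $G_k$.

We have $R_k-PL\ge\frac12R_k+L$. In each revolution, therefore, the steps at marked times advance $v''$ by at least $R_k/(2Q_k)$ in total. Since $\chi_k+1\le2\chi_k$, the sum of $\chi_k(\ell_j)$ over these times is at least $R_k/4$. In particular every revolution contains a marked time. A revolution takes at most $Q_k$ steps, and (H$_k$) follows.

For a $\bar\nu$-typical orbit of $S$, the number of revolutions per step is at least $\int\chi_k\,d\bar\nu/Q_k$. On the other hand, by the observation on marked times,
\[
1_{\{j\text{ marked}\}}\,\chi_k(\ell_j)\le\sum_{i=0}^{P-1}1_{G_k}(v_{j-i})\,\chi_k(T^i\ell_{j-i}).
\]
Averaging over $j$ and using $\sum_{i<P}\chi_k\circ T^i\le\omega_k$ gives \eqref{eq:visits}.
\end{proof}

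\begin{lem}\label{lem:ergodic}
The sequence $(\epsilon_k)$ can be chosen so that $S$ is ergodic for Lebesgue measure. Lebesgue measure is then the only invariant measure whose projection to the $(\xi,y)$-square is Lebesgue measure.
\end{lem}

\begin{proof}
The map $S$ is the extension of the baker's map by the cocycle $(\alpha,\Phi)$ with values in $\T^2$. By (F3), we must arrange that $e^{2\pi i(j_1\alpha+j_2\Phi)}$ is not a coboundary for any $(j_1,j_2)\ne(0,0)$. For $j_2=0$ this holds because the baker's map is weakly mixing.

Different sequences $(\epsilon_k)$ give functions $\Phi$ which differ by nonzero constants, and these constants are bounded. If two sequences both give a coboundary for a pair with $j_2\ne0$, weak mixing forces the constant to lie in $j_2^{-1}\Z$. So each pair excludes only finitely many of the uncountably many sequences.
\end{proof}

\subsection{The vector field}
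Fix $(\epsilon_k)$ as in Lemma~\ref{lem:ergodic}.

Over the delay interval, insert the plugs of generations $0,1,2,\dots$ successively. By (c), the fields converge in $C^\infty$. The limit is flat on the set of points which belong to chambers of all generations, and this set is null. Near any other point only finitely many changes are made. So the limit is a passage.

An orbit which crosses this passage stays away from the zeros, and hence meets only finitely many generations. Thus the passage realizes the identity, and crossing orbits run through the delay plugs as described in Section~\ref{ss:plugs}.

Over $I_0$ realize the shear by the function $\sum_kg_k/(2Q_k)$, which is smooth by (b). Over $I_k$, for $k\ge1$, realize the shear by $f_k/(2Q_k)$ as in Lemma~\ref{lem:shear}. These modifications of $X^\circ$ have a $C^\infty$ sum, and an orbit with $\xi>0$ meets only finitely many of them. We obtain a passage which realizes
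\[
(\ell,u)\mapsto(\ell,u+\varphi(\ell)),\qquad\varphi=\sum_{k\ge1}\frac{g_k+f_k}{2Q_k}.
\]

Together with the three turns, this defines a passage $X$ over $[0,\frac12]$. The involution
\[
I(t,x,u)=(-t,\sigma x,-u)
\]
preserves volume and reverses $X^\circ$. So $X$ extends uniquely to a smooth divergence-free field on $\T\times\cube\times\T$ with $I_*X=-X$.

Let $\Sigma$ be the section $\{t=\mathrm{const}\}$ at the entrance of the delay passage. We compute the return map $F$ to $\Sigma$. If $G$ is the map realized over $[0,\frac12]$, the map realized over $[\frac12,1]$ is the conjugate of $G^{-1}$ by $(\ell,u)\mapsto(\sigma\ell,-u)$. By \eqref{eq:turns}, $F$ is therefore the composition, in this order, of the shear by $\varphi$, the map $(\ell,u)\mapsto(\rho'\ell,-u)$, the shear by $-\varphi$, and the map $(\ell,u)\mapsto(\rho\ell,-u)$. Using \eqref{eq:cohom}, we get
\[
F(\ell,u)=\bigl(T\ell,\ u+\varphi(\ell)+\varphi(\rho'\ell)\bigr)=\bigl(T\ell,\ u+\Phi(\ell)+\Theta(T\ell)-\Theta(\ell)\bigr).
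\]
An orbit which returns to $\Sigma$ infinitely often in both time directions has a regular label. On such orbits, the substitution $v=u-\Theta(\ell)$ transforms $F$ into $S$.

\begin{prop}\label{prop:measures}
The volume is the only ergodic measure of $X$ which is not a point mass at a zero of $X$. Its entropy is $\log2$.
\end{prop}

\begin{proof}
Let $\nu$ be an ergodic measure which is not such a point mass. Then $\nu$ gives no mass to the zeros. Along all other orbits, $t$ is strictly increasing. By Poincar\'e recurrence, $\nu$-almost every orbit crosses $\Sigma$ infinitely often in both directions. The return time $r$ is bounded below. So $\nu$ is the suspension of an ergodic $S$-invariant probability measure $\bar\nu$ on the regular labels, and
\[
\int r\,d\bar\nu<\infty .
\]

Suppose that $v\in G_k$. By (C$_{k-1}$) and \eqref{eq:tails}, there is a chamber $C$ of generation $k$ with
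\[
|u-c_C(\ell)|\le\frac{R_k+|\vartheta_k(\ell)|+1}{Q_k}\le\frac{\eta_k}2 ,
\]
the distance being measured in $\T$. So the orbit runs through the delay plug in the first half of $C$, with $|w|\le\frac12$. There the field is $4\eta_k/\vol\, C$ times that of the plug. Lemma~\ref{lem:plugs} gives
\[
r\ \ge\ \frac{\upsilon_k}{4\eta_k}\cdot\frac{c_0\,\omega_k(\ell)}{3P_{k-1}}\cdot1_{G_k}(v).
\]
Combining this with \eqref{eq:visits} and \eqref{eq:L}, we obtain
\begin{equation}\label{eq:key}
\int r\,d\bar\nu\ \ge\ \frac{c_0\,\upsilon_k}{192\,P_{k-1}}\int\chi_k\,d\bar\nu\ \ge\ \frac{c_0\,k}{192}\,\bar\nu(E_k)\qquad(k\ge1).
\end{equation}

If the projection of $\bar\nu$ to the $(\xi,y)$-square were not Lebesgue measure, some word $\mathbf a$ would have probability different from $2^{-|\mathbf a|}$. The ergodic theorem would then give $\bar\nu(E_k)\to1$, contradicting \eqref{eq:key}. By Lemma~\ref{lem:ergodic}, $\bar\nu$ is Lebesgue measure. So there is at most one such $\nu$. The volume is invariant and gives no mass to the zeros; by ergodic decomposition it is this measure.

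The flux through $\Sigma$ is Lebesgue measure in the labels, and both the total flux and the total volume equal $1$. Hence the mean return time is $1$. The map $S$, being a torus extension of the baker's map, has entropy $\log2$. Abramov's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
It remains to transfer $X$ to $S^5\subset\C^2\times\R^2$. Let $h_2,h_3\colon(0,1)\to(-1,1)$ be the inverse distribution functions of the probability densities proportional to $1-h^2$ and $(1-h^2)^{3/2}$. Writing $h_2=h_2(x_2)$, $h_3=h_3(x_3)$ and $\varrho=\sqrt{(1-h_2^2)(1-h_3^2)}$, put
\[
\Pi(t,x,u)=\Bigl(\varrho\sqrt{x_1}\,e^{2\pi it},\ \varrho\sqrt{1-x_1}\,e^{2\pi iu},\ h_2\sqrt{1-h_3^2},\ h_3\Bigr).
\]
This is a diffeomorphism from $\T\times(0,1)^3\times\T$ onto the set $\{\zeta_1\zeta_2\ne0\}\subset S^5$, where $\zeta_1,\zeta_2$ are the two complex coordinates. It carries $dt\,dx\,du$ to $m$.

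The distance from $x$ to $\partial\cube$ is bounded above and below by constant multiples of positive powers of $|\zeta_1\zeta_2|$. Every derivative of $\Pi$ and of $\Pi^{-1}$ is bounded by a constant times a negative power of $|\zeta_1\zeta_2|$. Since $X$ is flat on $\partial\cube$, the field $\Pi_*X$ extends by zero to a smooth field on $S^5$, which is flat on the null set $\{\zeta_1\zeta_2=0\}$.

This gives (G1), and Proposition~\ref{prop:measures} gives (G2) and (G3). Finally, $\Pi$ transforms $I$ into the linear map which conjugates $\zeta_1$ and $\zeta_2$ and changes the signs of the two real coordinates. This map belongs to $SO(6)$, which proves (G4).
\end{proof}

\section{Concluding remarks}\label{s:remarks}

We have made no attempt to minimize the dimension. The coordinate $z$, for instance, serves only to make the reversing symmetry orientation-preserving. By \cite{Katok80} there are no examples on surfaces. Our argument does not decide whether volume-preserving examples exist in dimensions $3$ to $6$.

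Flat functions are used in both halves of the proof: they allow the counters to move by exact integers, and they allow the fixed points to be relocated. The method therefore says nothing about real-analytic systems. It would be interesting to know whether every real-analytic diffeomorphism with positive entropy is Bohr chaotic, and also whether a smooth uniquely ergodic diffeomorphism can be Bernoulli with respect to volume.

\end{document}
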